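\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Cat}{{\rm Cat}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title{On the spectral gap of generalized associahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the random walk on the clusters of an irreducible root
system of rank $n$ has relaxation time at least a constant multiple of
$n^{5/3}$. In type $A$ this disproves the conjecture of D.~Aldous that
the relaxation time of the flip walk on triangulations of a convex
polygon has order $n^{3/2}$.
\end{abstract}

\maketitle

\section{The result}
\label{intro}

Let $\Phi$ be an irreducible finite root system of rank $n$ and let
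$\Delta(\Phi)$ be its cluster complex, in the sense of S.~Fomin and
A.~Zelevinsky \cite{FZ}. The facets of this simplicial sphere, called
clusters, have $n$ elements each. Joining two clusters when they differ
in a single element gives a connected $n$-regular graph $G(\Phi)$, the
graph of the simple generalized associahedron of $\Phi$ \cite{CFZ}. In
type $A_n$ its vertices are the triangulations of a convex $(n+3)$-gon
and its edges are the flips of diagonals.

The face numbers of $\Delta(\Phi)$ and of its links are well understood
through their relation to noncrossing partitions; see \cite{Ath}. Much
less is known about how quickly one can move through this complex by
random flips. The basic invariant here is the \emph{spectral gap}
$\lambda(\Phi)$, the smallest positive eigenvalue of the Laplacian of
$G(\Phi)$. It is the largest number such that
\begin{equation}
\lambda(\Phi) \, \Var(F) \ \le \ \frac{1}{|V|} \sum_{\{\sigma,\sigma'\} \in E}
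\big( F(\sigma) - F(\sigma') \big)^2
\label{eq:gap}
\end{equation}
for all $F: V \to \mathbb{R}$, where $V$ and $E$ are the vertex and edge
sets of $G(\Phi)$ and the variance refers to the uniform distribution on
$V$. The \emph{flip walk} exchanges, at each step, a uniformly chosen
element of the current cluster. Its \emph{relaxation time} is
$n/\lambda(\Phi)$.

D.~Aldous \cite{Al1, Al2} conjectured that in type $A_n$ the relaxation
time has order $n^{3/2}$. A lower bound of this order comes from the
bottleneck found by M.~Molloy, B.~Reed and W.~Steiger \cite{MRS}, and to
our knowledge it has not been improved since. Polynomial upper bounds
were given in \cite{MRS, MT}. D.~Eppstein and D.~Frishberg \cite{EF}
lowered the upper bound to $n^3$, and V.L.~Alev, D.~Frishberg,
M.~Sarantis and P.~Tetali \cite{AFST} lowered it to $n^2$, in both cases
up to logarithmic factors. Types $B$ and $D$ were studied by W.~Chang,
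C.~Defant and D.~Frishberg \cite{CDF}. The purpose of this paper is to
show that the conjecture fails by a power of $n$, and that the same lower
bound holds in every type.

\begin{theorem}
There is an absolute constant $C$ such that
\begin{equation}
\lambda(\Phi) \ \le \ C \, n^{-2/3}
\label{eq:main}
\end{equation}
for every irreducible finite root system $\Phi$ of rank $n$.
Equivalently, the relaxation time of the flip walk on $G(\Phi)$ is at
least $n^{5/3}/C$.
\label{thm:main}
\end{theorem}

By \cite[Theorem 12.5]{LP} the mixing time of the lazy flip walk is then
also at least a constant multiple of $n^{5/3}$. The theorem cannot be
proved by exhibiting a better bottleneck, since in type $A$ the edge
expansion of $G(\Phi)$ is at least $n^{-1/2}$ up to a logarithmic factor
\cite{EF}. We do not determine the exact order of $\lambda(\Phi)$; indeed
$5/3$ can be improved slightly (Remark \ref{rem:better}). The argument
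also refutes the companion conjecture of \cite{Al2} on cladograms (Remark
\ref{rem:clad}).

The proof (Section \ref{proof}) constructs a test function for
(\ref{eq:gap}) from two ingredients. The first is enumerative (Section
\ref{pre}). We associate to each cluster a composition, on which flips
act by merging or splitting parts, and we estimate its distribution from
the product structure of links. The second is an auxiliary Markov process
on words (Section \ref{words}), whose lifetime satisfies an exact
differential equation. This equation turns out to be a continuous-time
form of the recursion for distances in the random series-parallel graph
of B.~Hambly and J.~Jordan \cite{HJ}. We bound its solution by means of
the increasing concave order, a standard tool for which we refer to
\cite{SS}. The proof uses none of the mixing results quoted above.

\section{Clusters and compositions}
\label{pre}

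Throughout this section $\Phi$ has one of the classical types, which is
kept fixed while the rank varies. We write $\Cat_k = \frac{1}{k+1}
\binom{2k}{k}$.

\subsection{Polygon models.}
Let $p = n+3$ in type $A_n$, let $p = n+1$ in types $B_n$ and $C_n$, and
let $p = n$ in type $D_n$. We write $\Delta_p$ for $\Delta(\Phi)$ and call
its vertices \emph{arcs}. In type $A$ the arcs are the diagonals of a
convex $p$-gon. In types $B$ and $C$ they are the diameters and the
centrally symmetric pairs of diagonals of a regular $2p$-gon
\cite[Section 3.5]{FZ}. In type $D$ they are the tagged arcs of a $p$-gon
with one puncture \cite{FST}. In each case the faces are the sets of
pairwise compatible (noncrossing) arcs. The number $\kappa(p)$ of
clusters is equal to
\begin{equation}
\Cat_{p-2}, \qquad \binom{2p-2}{p-1}, \qquad
3\binom{2p-2}{p-1} - 2\,\Cat_{p-1}
\label{eq:kappa}
\end{equation}
in the three cases, respectively.

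Let $N \le p-4$ and label $N+1$ consecutive corners of the polygon as $0,
1,\dots,N$. For $0 \le i < j \le N$ with $j - i \ge 2$, the \emph{chord}
$[i,j]$ is the arc which cuts off the corners $i+1,\dots,j-1$. In types
$B$ and $C$ it comes with its antipodal copy, and in type $D$ the part
cut off does not contain the puncture. We say that $[i',j']$ is
\emph{nested} in $[i,j]$ if $i \le i' < j' \le j$. We need only the
following two properties, which are immediate from the models.
\begin{enumerate}
\itemsep=0pt
\item[(P1)] An arc is incompatible with $[i,j]$ if and only if it has an
endpoint among $i+1,\dots,j-1$ and is not a chord nested in $[i,j]$.
\item[(P2)] Cutting along $[i,j]$ identifies the clusters containing
$[i,j]$ with the pairs consisting of a triangulation of the polygon with
corners $i,\dots,j$ and a cluster of $\Delta_{p-(j-i-1)}$.
\end{enumerate}

\subsection{The composition of a cluster.}
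For a face $\tau$ let $A(\tau)$ be the set of those $a \in \{0,
1,\dots,N\}$ for which $\tau$ contains no chord $[i,j]$ with $i < a < j$.
If $\sigma$ is a cluster we write
\[ A(\sigma) = \{0 = a_0 < a_1 < \cdots < a_r = N\} \]
and call the sets $\{a_{i-1}+1,\dots,a_i\}$ the \emph{blocks} of $\sigma$.
Their sizes $s_i = a_i - a_{i-1}$ form a composition $s(\sigma) =
(s_1,\dots,s_r)$ of $N$ with $r = r(\sigma)$ parts. The maximal chords of
$\sigma$, with respect to nesting, are the $[a_{i-1}, a_i]$ with $s_i \ge
2$.

\begin{lemma}
Let $\sigma, \sigma'$ be adjacent clusters with $A(\sigma) \ne
A(\sigma')$. Then the blocks of one of them arise from those of the other
by merging two consecutive blocks. Moreover, given a cluster and two of
its consecutive blocks, at most one adjacent cluster realizes their
merging.
\label{lem:edges}
\end{lemma}
\begin{proof}
Write $\sigma = \tau \cup \{\delta\}$ and $\sigma' = \tau \cup
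\{\delta'\}$, so that $\delta$ and $\delta'$ are incompatible. We have
$A(\sigma) = A(\tau)$ unless $\delta$ is a maximal chord of $\sigma$. In
the latter case $A(\tau) = A(\sigma) \cup \{a\}$, where $a$ is the third
corner of the triangle of $\sigma$ lying under $\delta$. The same holds
for $\sigma'$.

Suppose that both $\delta = [i,j]$ and $\delta' = [i',j']$ are maximal
chords of their clusters. As they are incompatible, we may assume that $i
< i' < j < j'$. By (P1), an arc compatible with both of them is
compatible with $[i,j']$. Thus $[i,j']$ is compatible with all elements
of $\sigma$ and so belongs to $\sigma$, contrary to the maximality of
$\delta$.

We may therefore assume that $A(\sigma) = A(\tau) = \{a_0,\dots,a_r\}$
and $A(\sigma') = A(\sigma) \setminus \{a_i\}$ for some $0 < i < r$. This
proves the first statement. The second follows because $\delta' =
[a_{i-1}, a_{i+1}]$ and $\delta$ is the only element of $\sigma$
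incompatible with $\delta'$.
\end{proof}

\subsection{Enumeration.}
For $m \ge 4$ and $r \ge 0$ let $X(m,r)$ be the number of clusters of
$\Delta_{m+r}$ which contain no chord on the corners $0,\dots,r$. Define
\begin{align*}
\alpha(k,r) &= \binom{2k+r}{k} - \binom{2k+r}{k-1}
 = \frac{r+1}{2k+r+1} \binom{2k+r+1}{k}, \\
\beta(k,r) &= \sum_{j=k}^{k+r} \binom{2k+r}{j}
 = 2^{2k+r} - 2 \sum_{j \ge 1} \binom{2k+r}{k-j}.
\end{align*}
We have $\binom{2k+r+1}{j} \ge \binom{2k+r+1}{k}$ for $k \le j \le k+r$,
and hence
\begin{equation}
\alpha(k,r) \le \frac{2^{2k+r+1}}{2k+r+1}, \qquad \beta(k,r) \le 2^{2k+r}.
\label{eq:bounds}
\end{equation}

\begin{lemma}
The number $X(m,r)$ is equal to $\alpha(m-2,r)$ in type $A$, to
$\beta(m-1,r)$ in types $B$ and $C$, and to $3\beta(m-1,r) -
2\alpha(m-1,r)$ in type $D$.
\label{lem:X}
\end{lemma}
\begin{proof}
We have $X(m,0) = \kappa(m)$ and $X(m,1) = \kappa(m+1)$, and these values
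agree with the proposed formulas by (\ref{eq:kappa}). Let $r \ge 2$.
There are $X(m+1,r-1)$ clusters of $\Delta_{m+r}$ with no chord on
$0,\dots,r-1$. Since every chord of a cluster has a chord $[i,i+2]$ of
that cluster nested in it, such a cluster has a chord on $0,\dots,r$ if
and only if it contains $[r-2,r]$. By (P2) there are $X(m+1,r-2)$ of the
latter, and so
\[ X(m,r) = X(m+1,r-1) - X(m+1,r-2). \]
The functions $2^{2m+r}$ and $\binom{2m+r+e}{m+d}$, for fixed integers
$d, e$, satisfy the same recurrence. Hence so do the proposed formulas.
\end{proof}

For $s \ge 1$ let $q(s) = 2 \cdot 4^{-s} \, \Cat_{s-1}$, so that
\begin{equation}
\sum_{s \ge 1} q(s) \, z^s \ = \ 1 - \sqrt{1-z}.
\label{eq:q}
\end{equation}

\begin{lemma}
There are absolute constants $C_0, c_0 > 0$ such that the following hold
for all sufficiently large $n$, all $n/4 \le N \le n/2$ and a uniformly
random cluster $\sigma$.
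\begin{enumerate}
\itemsep=0pt
\item[(i)] $\PP \big( s(\sigma) = (s_1,\dots,s_r) \big) \le C_0 \sqrt{n}
\, q(s_1) \cdots q(s_r)$ for every composition $(s_1,\dots,s_r)$ of $N$.
\item[(ii)] $\Var \, r(\sigma) \ge c_0 \, n$.
\end{enumerate}
\label{lem:law}
\end{lemma}
\begin{proof}
Let $m = p - N \ge n/2$. Cutting along all maximal chords shows that the
probability in (i) is equal to
\[ \frac{X(m,r)}{\kappa(p)} \prod_{i=1}^r \Cat_{s_i - 1} \ = \
\frac{4^N \, X(m,r)}{2^r \, \kappa(p)} \prod_{i=1}^r q(s_i). \]
We now use Lemma \ref{lem:X}, the bounds (\ref{eq:bounds}) and Stirling's
formula. In type $A$ we have $X(m,r) \le 2^r 4^m / m$, while $\kappa(p)$
has order $4^p p^{-3/2}$. In the other types we have $X(m,r) \le 2^r
4^m$, while $\kappa(p)$ has order $4^p p^{-1/2}$. This proves (i).

The sum of $\prod_i \Cat_{s_i-1}$ over the compositions of $N$ with $r$
parts is the ballot number $\alpha(N-r,r-1)$. By (\ref{eq:bounds}) the
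corresponding sum of $\prod_i q(s_i)$ is at most $1/N$. Therefore
$r(\sigma)$ takes each value with probability at most $\eta =
4C_0/\sqrt{n}$. If $\eta \le 1/4$, the interval of length $1/(4\eta)$
centered at the mean of $r(\sigma)$ has probability at most $1/2$. The
variance is then at least $1/(128 \eta^2)$, which proves (ii).
\end{proof}

\section{A Markov process on words}
\label{words}

For $0 < x \le 1$ let $\Omega_x$ be the set of finite words, including
the empty word $\emptyset$, with letters in the open interval $(x,1)$.
The length of $w$ is denoted by $|w|$. Let $\pi_x$ be the measure on
$\Omega_x$ which is equal to $x$ times Lebesgue measure on each cube
$(x,1)^k$. It is the law of a sequence of independent uniform elements of
$(0,1)$, stopped just before its first term which is at most $x$. In
particular $\pi_x(\emptyset) = x$, and $|w|+1$ is geometric with mean
$1/x$ and variance at most $1/x^2$.

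Given $w = w_1 \cdots w_k$ we set $w_0 = w_{k+1} = 0$. For $0 \le i \le
k$ we refer to the space between $w_i$ and $w_{i+1}$ as the $i$th
\emph{junction} of $w$. If $k \ge 1$, we let $w^{(i)}$ be the word
obtained by deleting the larger of $w_i$ and $w_{i+1}$ (one of them, if
they are equal). We also set $\emptyset^{(0)} = \partial$, where
$\partial$ is an additional state. For a function $f$ on $\Omega_x$ we
let $f(\partial) = 0$ and
\[ Df(w) \ = \ \sum_{i=0}^{|w|} \big( f(w) - f(w^{(i)}) \big)^2. \]
This section is devoted to the proof of the following statement.

\begin{proposition}
For every $0 < x \le 1$ there is a measurable function $f: \Omega_x \to
[0,1]$ such that
\[ \int f \, d\pi_x \ \ge \ \frac{1}{3} \qquad \text{and} \qquad
\int Df \, d\pi_x \ \le \ \frac{x^{4/3}}{4}. \]
\label{prop:f}
\end{proposition}

\subsection{The process.}
The \emph{$x$-process} is the continuous-time Markov process on $\Omega_x
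\cup \{\partial\}$, absorbed at $\partial$, with the following
transitions at each junction $i$ of the current word $w$.
\begin{enumerate}
\itemsep=0pt
\item[(a)] The word $w$ is replaced by $w^{(i)}$ at rate one.
\item[(b)] Each of $w_i$ and $w_{i+1}$ gives birth, with intensity $dy$,
to a letter $y \in (x,1)$ larger than itself, which is inserted at this
junction.
\end{enumerate}
The total jump rate at $w$ is at most $3(|w|+1)$ and each jump adds at
most one letter, so the process does not explode. A letter is deleted at
a rate equal to the number of its smaller neighbors, and the same number
is the intensity with which it is inserted. Thus the process on
$\Omega_x$, killed on reaching $\partial$, is reversible with respect to
$\pi_x$.

Let $\zeta \in [0,\infty]$ be the time at which $\partial$ is reached and
let $S_x(t)$ be the probability that $\zeta > t$ for the $x$-process
started at $\emptyset$. For $\ell \ge 0$ let $T_\ell$ have the law of
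$\zeta$ for the $x$-process started from $\pi_x$, where $x = e^{-\ell}$.
Note that $T_0$ is exponential with mean one. By reversibility, the
process started from $\pi_x$ is at $\emptyset$ at time $u$ with
probability $x S_x(u)$. Since killing occurs only from $\emptyset$, and
at rate one, we have
\begin{equation}
\PP(T_\ell \le t) \ = \ x \int_0^t S_x(u) \, du.
\label{eq:TS}
\end{equation}

\subsection{The lifetime.}
In what follows, a prime on a random variable indicates an independent
copy, and $u \wedge v$ stands for $\min(u,v)$.

\begin{lemma}
For every $t \ge 0$ we have
\begin{equation}
\frac{d}{d\ell} \, \PP(T_\ell > t) \ = \ 2 \, \PP(T_\ell + T'_\ell > t)
+ \PP(T_\ell \wedge T'_\ell > t) - 3 \, \PP(T_\ell > t).
\label{eq:ode}
\end{equation}
\label{lem:ode}
\end{lemma}
\begin{proof}
Let $0 < \varepsilon < x$ and consider the $(x-\varepsilon)$-process
started at $\emptyset$. Call a letter \emph{small} if it is at most $x$.
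The small letters cut the word into possibly empty \emph{pieces}, which
belong to $\Omega_x$, and every junction of the word is a junction of
exactly one piece.

As far as letters larger than $x$ are concerned, a small letter behaves
exactly as the boundary letters $w_0$ and $w_{k+1}$ do. A small letter is
deleted only when transition (a) occurs at the junction of an adjacent
empty piece. This removes that piece and leaves all other pieces intact.
A small letter can be born only from a small or boundary letter. This
creates a new empty piece, between the parent and the child, and again
leaves the other pieces intact.

Consequently the pieces evolve as independent $x$-processes, each started
at $\emptyset$ when it is created and removed when it is killed. The
whole process is killed when its last piece is removed. New pieces are
created at a total rate which is at most $2\varepsilon$ times the number
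of pieces, and which is equal to $2\varepsilon$ when there is just one
piece.

The probability that two or more pieces are created by time $t$ is at
most $4 \varepsilon^2 t^2$. Outside this event, the process survives
beyond time $t$ while the initial piece does not precisely when a piece
is created at some time $u$, the initial piece is removed during $(u,t]$
and the new piece lives for longer than $t-u$. Hence
\[ S_{x-\varepsilon}(t) - S_x(t) \ = \ 2\varepsilon \int_0^t
\big( S_x(u) - S_x(t) \big) S_x(t-u) \, du \ + \ O(\varepsilon^2 t^2), \]
with an absolute implied constant. The integral is at most $t$. It
follows that $S_x(t)$ is Lipschitz in $x$, uniformly for bounded $t$, and
then that it is continuously differentiable in $x$ with
\begin{equation}
- \frac{d}{dx} S_x(t) \ = \ 2 \int_0^t \big( S_x(u) - S_x(t) \big)
S_x(t-u) \, du.
\label{eq:S}
\end{equation}

Now let $x = e^{-\ell}$, $g = x S_x$ and $G(t) = \PP(T_\ell \le t) =
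\int_0^t g$. Since $d/d\ell = -x \, d/dx$, equations (\ref{eq:TS}) and
(\ref{eq:S}) give
\[ \frac{d}{d\ell} \, G(t) \ = \ - G(t) + 2 \int_0^t (g * g - g G)
\ = \ - G(t) + 2 \, \PP(T_\ell + T'_\ell \le t) - G(t)^2. \]
Substituting $G(t) = 1 - \PP(T_\ell > t)$ yields (\ref{eq:ode}).
\end{proof}

Let $R$ be the nonnegative random variable with $\PP(R > t) = \frac{2}{3}
e^{-t}$ for $t \ge 0$, and let $R_\ell = e^{4\ell/3} R$.

\begin{lemma}
We have $\EE (T_\ell \wedge t) \ge \EE (R_\ell \wedge t)$ for all $\ell,
t \ge 0$.
\label{lem:compare}
\end{lemma}
\begin{proof}
For a random variable $Z$ with values in $[0,\infty]$ put
\[ Q_t(Z) \ = \ 2 \, \EE \big( (Z+Z') \wedge t \big) +
\EE ( Z \wedge Z' \wedge t ). \]
Integrating (\ref{eq:ode}) over $[0,t]$ we get
\begin{equation}
\frac{d}{d\ell} \, \EE (T_\ell \wedge t) \ = \ Q_t(T_\ell) -
3 \, \EE (T_\ell \wedge t).
\label{eq:sol}
\end{equation}
We claim that
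\begin{equation}
\frac{d}{d\ell} \, \EE (R_\ell \wedge t) \ \le \ Q_t(R_\ell) -
3 \, \EE (R_\ell \wedge t).
\label{eq:sub}
\end{equation}
By scaling it suffices to check this at $\ell = 0$. The left-hand side is
then $\int_0^t \frac{8}{9} u e^{-u} du$. Since $\PP(R+R' > u) =
(\frac{8}{9} + \frac{4}{9} u) e^{-u}$, the right-hand side is
\[ \int_0^t \Big( \tfrac{8}{9} \, u e^{-u} - \tfrac{2}{9} \, e^{-u} +
\tfrac{4}{9} \, e^{-2u} \Big) \, du. \]
The second expression exceeds the first by $\frac{2}{9} (e^{-t} -
e^{-2t}) \ge 0$, as claimed.

Let $d(\ell,t) = \EE (R_\ell \wedge t) - \EE (T_\ell \wedge t)$ and
$d(\ell) = \sup_{t \ge 0} d(\ell,t)$. Then $0 \le d(\ell) \le
e^{4\ell/3}$ and $d(0) = 0$. For fixed $v$ and $t$, each of the functions
\[ u \mapsto (u+v) \wedge t \qquad \text{and} \qquad
u \mapsto u \wedge v \wedge t \]
is the sum of a constant and a function $u \mapsto u \wedge t_1$ with
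$t_1 \ge 0$. Replacing the two copies of $R_\ell$ by copies of $T_\ell$,
one at a time, we find that $Q_t(R_\ell) - Q_t(T_\ell) \le 6 \, d(\ell)$.
By (\ref{eq:sol}) and (\ref{eq:sub}),
\[ \frac{d}{d\ell} \big( e^{3\ell} d(\ell,t) \big) \ \le \
6 \, e^{3\ell} d(\ell). \]
Hence $d(\ell) \le 6 \int_0^\ell d(u) \, du$, and Gronwall's inequality
gives $d(\ell) = 0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:f}.}
Let $x = e^{-\ell}$ and $\theta = x^{4/3}$, and define
\[ f(w) \ = \ 1 - \EE_w \, e^{-\theta \zeta}, \]
where $\EE_w$ refers to the $x$-process started at $w$. We have $1 -
e^{-\theta u} = \int_0^\infty (u \wedge t) \, \theta^2 e^{-\theta t} dt$
for $u \in [0,\infty]$. Lemma \ref{lem:compare} therefore gives
\[ \int f \, d\pi_x \ = \ \EE \big( 1 - e^{-\theta T_\ell} \big) \ \ge \
\EE \big( 1 - e^{-R} \big) \ = \ \frac{1}{3}. \]

Let $L$ be the generator of the process. Conditioning on the first jump
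shows that $-Lf = \theta (1-f)$ on $\Omega_x$. In the integral $\int f
\cdot (-Lf) \, d\pi_x$, a deletion $w \to w^{(i)}$ contributes $f(w)
(f(w) - f(w^{(i)}))$. By reversibility, the reverse insertion contributes
$f(w^{(i)}) (f(w^{(i)}) - f(w))$ with the same weight. The killing
transition has no reverse and contributes $f(\emptyset)^2$. All integrals
converge because $f$ is bounded and $|w|$ is integrable. Therefore
\[ \int Df \, d\pi_x \ = \ \int f \cdot (-Lf) \, d\pi_x \ = \
\theta \int f (1-f) \, d\pi_x \ \le \ \frac{\theta}{4}, \]
which completes the proof. \qed

\section{Proof of Theorem \ref{thm:main}}
\label{proof}

Since $\lambda(\Phi) \le 2n$, we may assume that $n$ is large, and in
particular that $\Phi$ has classical type. Let $C_0$ and $c_0$ be as in
Lemma \ref{lem:law} and let $C_1 = 10 \, C_0$. We fix a constant $K > 1$
such that
\begin{equation}
\frac{c_0 K^2}{18} - 3 \, C_1 K \ \ge \ 1,
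\label{eq:K}
\end{equation}
assume that $n > K^2$, and set $x_0 = n^{-1/2}$ and $x = K x_0$.

\vspace{0.1in}
\noindent
\emph{Proof of Theorem \ref{thm:main}.} We proceed in three steps.

\vspace{0.1in}
\noindent
{\bf Step 1.} \emph{From clusters to words.} Choose $N$ uniformly among
the integers in $[n/4,n/2]$. Then choose independent marks
$U_1,\dots,U_N$ with density $2u/(1-x_0^2)$ on $(x_0,1)$, and write
$\omega = (N, U_1,\dots,U_N)$. For a cluster $\sigma$ with blocks
$B_1,\dots,B_r$ define the word
\[ Y_\omega(\sigma) = Y_1 \cdots Y_r \in \Omega_{x_0}, \qquad
Y_i = \min_{j \in B_i} \, U_j. \]
Merging $B_i$ with $B_{i+1}$ replaces this word by
$Y_\omega(\sigma)^{(i)}$. We claim that, if $\sigma$ is uniform and
independent of $\omega$, then
\begin{equation}
\EE \, h(Y_\omega(\sigma)) \ \le \ C_1 \int h \, d\pi_{x_0}
\label{eq:dom}
\end{equation}
for every measurable $h \ge 0$.

Indeed, the minimum of $s$ marks has density $(1-x_0^2)^{-s} \rho_s(y)$
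on $(x_0,1)$, where $\rho_s(y) = 2sy(1-y^2)^{s-1}$. Setting $z = 1-y^2$
in (\ref{eq:q}) and differentiating gives $\sum_s q(s) \rho_s(y) = 1$.
Each value of $N$ has probability at most $5/n$, and $(1-x_0^2)^{-N} \le
2$. A composition determines its sum $N$. Hence, by Lemma \ref{lem:law}
(i), the density of $Y_\omega(\sigma)$ at the word $y_1 \cdots y_r$ is at
most
\[ \frac{5}{n} \cdot 2 \cdot C_0 \sqrt{n} \sum_{s_1,\dots,s_r \ge 1} \
\prod_{i=1}^r q(s_i) \, \rho_{s_i}(y_i) \ = \ C_1 x_0. \]
This proves (\ref{eq:dom}).

\vspace{0.1in}
\noindent
{\bf Step 2.} \emph{The test function and its energy.} Let $f$ be the
function on $\Omega_x$ given by Proposition \ref{prop:f}. The letters of
$w \in \Omega_{x_0}$ which are at most $x$ cut $w$ into possibly empty
pieces $u_1,\dots,u_M \in \Omega_x$. We define
\[ F(w) = \sum_{j=1}^M f(u_j), \qquad
F_\omega(\sigma) = F(Y_\omega(\sigma)). \]
If $w$ has law $\pi_{x_0}$, then $M$ is geometric with mean $x/x_0 = K$
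and, given $M$, the pieces are independent with law $\pi_x$.

Let $0 < i < |w|$. The $i$th junction of $w$ is a junction of exactly one
piece $u$. If $u$ is nonempty, then passing from $w$ to $w^{(i)}$
performs the corresponding deletion in $u$. If $u$ is empty, it removes
$u$ from the list of pieces. The other pieces do not change. Since
$f(\partial) = 0$, we get
\[ \sum_{0 < i < |w|} \big( F(w) - F(w^{(i)}) \big)^2 \ \le \
\sum_{j=1}^M Df(u_j). \]

Now apply (\ref{eq:gap}) to $F_\omega$, for fixed $\omega$. By Lemma
\ref{lem:edges}, every edge which contributes to the right-hand side
merges two consecutive blocks of one of its endpoints, and it is
determined by that endpoint and those blocks. Averaging over $\omega$ and
using (\ref{eq:dom}), we obtain
\begin{equation}
\lambda(\Phi) \ \EE \, \Var(F_\omega) \ \le \ C_1 K \int Df \, d\pi_x
\ \le \ \frac{C_1 K^{7/3}}{4} \, n^{-2/3}.
\label{eq:energy}
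\end{equation}

\vspace{0.1in}
\noindent
{\bf Step 3.} \emph{The variance.} Let $a = \int f \, d\pi_x \ge 1/3$.
Since $|w| + 1 = \sum_j (|u_j| + 1)$, we have
\[ Z(w) \ := \ F(w) - a x (|w|+1) \ = \ \sum_{j=1}^M
\Big( f(u_j) - a x (|u_j|+1) \Big). \]
Under $\pi_{x_0}$ and given $M$, the summands are independent, with mean
zero and standard deviation at most $\frac{1}{2} + 1$. Thus $\int Z^2 \,
d\pi_{x_0} \le 3K$.

For fixed $\omega$ we have $a x (r(\sigma)+1) = F_\omega(\sigma) -
Z(Y_\omega(\sigma))$, and so
\[ a^2 x^2 \, \Var \, r(\sigma) \ \le \ 2 \, \Var(F_\omega) + 2 \,
\EE_\sigma \, Z(Y_\omega(\sigma))^2. \]
By Lemma \ref{lem:law} (ii) the left-hand side is at least $c_0 K^2/9$.
Averaging over $\omega$ and using (\ref{eq:dom}) and (\ref{eq:K}) gives
\begin{equation}
\EE \, \Var(F_\omega) \ \ge \ \frac{c_0 K^2}{18} - 3 \, C_1 K \ \ge \ 1.
\label{eq:variance}
\end{equation}
The theorem follows from (\ref{eq:energy}) and (\ref{eq:variance}). \qed

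\begin{remark}
The exponent $5/3$ was chosen for the simplicity of (\ref{eq:sub}). Take
instead $\PP(R > t) = \frac{3}{4} e^{-t}$ and $R_\ell = e^{1.36 \, \ell}
R$. At $\ell = 0$ the right-hand side of (\ref{eq:sub}) then exceeds the
left-hand side by $\frac{3}{4}$ times
\[ 0.015 \, (1 - e^{-2t}) \ + \ e^{-t} \big( 0.36 \, (1 - e^{-t}) -
0.14 \, t \big). \]
For $t \le 2$ both terms are nonnegative, because $1 - e^{-t} \ge 0.43 \,
t$. For $t \ge 2$ the first term exceeds $0.014$, and the second is at
least $e^{-t}(0.31 - 0.14 \, t) > -0.006$. So (\ref{eq:sub}) still holds.
The rest of the proof, with $\theta = x^{1.36}$, shows that the
relaxation time is at least a constant multiple of $n^{1.68}$. In type
$A$ the true exponent, if it exists, therefore lies between $1.68$ and
$2$.
\label{rem:better}
\end{remark}

\begin{remark}
Consider the cladograms (unrooted binary trees) with leaves labeled
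$1,\dots,N+2$, two of them being adjacent if they differ by a nearest
neighbor interchange. Let $\lambda_N$ be the spectral gap of this regular
graph of degree $2N-2$. We claim that $\lambda_n = O(n^{-2/3})$. Thus the
branch-rotation chain of \cite{Al2} also has relaxation time at least a
constant multiple of $n^{5/3}$.

Deleting the last leaf is a map with fibers of equal size. It sends the
neighbors of a cladogram either to the image of that cladogram or,
injectively, to neighbors of the image. Pulling back test functions shows
that $\lambda_n \le \lambda_N$ for $N \le n$. We may therefore choose $N$
at random in $[n/4,n/2]$, as in Step 1.

Define the blocks of a cladogram to be the leaf sets of the subtrees
hanging from the path between leaves $N+1$ and $N+2$, taken in order.
There are $(2s-3)!! = s! \, 2^s q(s)$ rooted binary trees on $s$ labeled
leaves and $(2N-1)!!$ cladograms. Hence the block sizes are
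$(s_1,\dots,s_r)$ with probability $4^N \binom{2N}{N}^{-1} \prod_i
q(s_i)$. This gives part (i) of Lemma \ref{lem:law}, from which part (ii)
was deduced.

An interchange either preserves the sequence of blocks, or merges two
consecutive blocks, or reverses such a merging, or swaps two consecutive
blocks. Given a cladogram and two consecutive blocks, exactly one
interchange merges them and exactly one swaps them. The two endpoints of
a swap yield the same word when the two blocks are merged. Hence the
swaps contribute at most twice as much to the energy as the mergings do.
Steps 1--3 now apply, with an additional factor of $3$ in
(\ref{eq:energy}).
\label{rem:clad}
\end{remark}

\end{document}
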